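\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=green,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\Bm}{\mathbf{B}_{-}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Diminished base loci of big line bundles]{Failure of Closedness for Diminished Base Loci of Big Line Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct big line bundles whose diminished base locus is not Zariski closed, on smooth complex projective varieties of every dimension at least five. This settles, for line bundles, a question of Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa which Lesieutre had answered for $\bR$-divisors.
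\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties below are defined over the complex numbers.
\vspace*{10pt}

A pseudoeffective divisor on a smooth projective surface has a Zariski decomposition, and its failure to be nef is concentrated on the finitely many curves of the negative part. In higher dimension such a decomposition need not exist on any birational model \cite{Nak04}. One can still define the locus where a divisor fails to be nef \cite{Nak04,Bou04,ELMNP06}, and this locus is our subject. Its elementary properties are collected in \S\ref{S:base loci}.

\begin{defn}
Let $D$ be an $\bR$-divisor on a smooth projective variety $X$. The \textit{diminished base locus} of $D$, also called the \textit{restricted base locus} or the \textit{non-nef locus}, is
$$\Bm(D):=\bigcup_A \Bs(D+A),$$
where
\begin{itemize}
\item $A$ runs over the ample $\bR$-divisors such that $D+A$ is a $\bQ$-divisor, and
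\item $\Bs(D+A)$ denotes the stable base locus.
\end{itemize}
\end{defn}

The set $\Bm(D)$ is a countable union of closed subvarieties. Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa raised the question whether it is always Zariski closed \cite[\S1]{ELMNP06}.

When $X$ is a surface, the answer is yes by the Zariski decomposition. When $D$ is a big Cartier divisor with finitely generated section ring, the answer is again yes, since then $\Bm(D)=\Bs(D)$. For an arbitrary big Cartier divisor, $\Bm(D)$ is the increasing union of the zero loci of the asymptotic multiplier ideals $\cJ(\|mD\|)$ by \cite[\S2]{ELMNP06}. In this case the question asks whether these zero loci stabilise.

For $\bR$-divisors, Lesieutre showed that the answer is no \cite{Les14}. He found a pseudoeffective counterexample on the blow up of $\bP^3$ at nine very general points, and deduced from it a big counterexample on a fourfold. His construction starts from an eigenvector of a Cremona action with irrational eigenvalue, so it leaves open the case of line bundles. We show that closedness fails for line bundles too, even for big ones.

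\begin{thm}\label{thm:main}
For every $n\geq 5$, there exist a smooth projective variety $X$ of dimension $n$ and a big Cartier divisor $D$ on $X$ such that $\Bm(D)$ is not Zariski closed. More precisely, $X$ contains a K3 surface $S\not\subset\Bm(D)$ such that $\Bm(D)$ contains infinitely many smooth rational curves of $S$.
\end{thm}

In particular, the zero loci of the ideals $\cJ(\|mD\|)$ do not stabilise. We do not know whether there are such examples in dimension $3$ or $4$.

Theorem \ref{thm:main} follows from a general statement. At the cost of two dimensions, the diminished base locus of an $\bR$-divisor with one quadratic irrational coefficient can be reproduced by a big line bundle.

\begin{thm}\label{thm:transfer}
Let $Z$ be a smooth projective variety of dimension at least $2$, and let $\Lambda=L-\sigma M$ be a pseudoeffective $\bR$-divisor on $Z$, where
\begin{enumerate}
\item $L$ is a $\bQ$-divisor,
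\item $M$ is a smooth prime divisor, and
\item $\sigma$ is a positive quadratic irrational number.
\end{enumerate}
Then for every $n\geq\dim Z+2$, there exist a smooth projective variety $X$ of dimension $n$, a closed embedding $Z\subset X$, and a big Cartier divisor $D$ on $X$ such that
$$\Bm(D)\cap Z=\Bm(\Lambda)\cup M.$$
\end{thm}

Cutkosky discovered that the asymptotic order of vanishing of a big line bundle along a prime divisor can be irrational \cite{Cut86}. We arrange for this order to be exactly $\sigma$, along a divisor which cuts out $M$ on $Z$. To do so we need an auxiliary variety with a prescribed irrational pseudoeffective threshold. For $n=\dim Z+2$ we obtain it from Nagata's conjecture, recently proved by OpenAI \cite{Ope26}. For larger $n$ a projective bundle of the kind used in \cite{Cut86} suffices. Thus Theorem \ref{thm:main} depends on \cite{Ope26} only when $n=5$.

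We apply Theorem \ref{thm:transfer} to an eigenvector of a birational automorphism of a Calabi-Yau threefold. The idea of producing non-closed loci from such eigenvectors is Lesieutre's \cite{Les14}. Since we need a divisor of the particular shape $L-\sigma M$, we work out a different example in \S\ref{S:K3} and \S\ref{S:CY}.

\section{Preliminaries}

\subsection{Diminished base loci}\label{S:base loci}

Our general references are \cite{Laz04,ELMNP06}. Let $X$ be a smooth projective variety. We write $N^1(X)$ for the real vector space of numerical classes of $\bR$-divisors. For a point $x\in X$, let $P_x\subset N^1(X)$ be the convex cone of classes of effective $\bR$-divisors whose support does not contain $x$. We will use the following standard description of $\Bm$.

\begin{lemma}\label{lem:cone}
We have $x\notin\Bm(D)$ if and only if the class of $D$ lies in the closure of $P_x$.
\end{lemma}

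\begin{proof}
If $x\notin\Bm(D)$, then the class of $D+A$ lies in $P_x$ for every ample $A$ such that $D+A$ is a $\bQ$-divisor. The class of such an $A$ can be arbitrarily small.

Conversely, assume that the class of $D$ lies in the closure of $P_x$, and fix $A$ as above. There is an effective $\bR$-divisor $G$ with $x\notin\Supp G$ such that $D+A-G$ is ample. After perturbing its coefficients, we may assume that $G$ is a $\bQ$-divisor. Then $\Bs(D+A)\subset\Supp G$.
\end{proof}

\begin{rem}\label{rem:properties}
By Lemma \ref{lem:cone}, $\Bm(D)$ depends only on the ray spanned by $D$ in $N^1(X)$, and the following hold.
\begin{enumerate}
\item $\Bm(D+D')\subset\Bm(D)\cup\Bm(D')$.
\item If $D$ is effective, then $\Bm(D)\subset\Supp D$.
\item If $f:X'\to X$ is a morphism of smooth projective varieties, then $\Bm(f^*D)\subset f^{-1}(\Bm(D))$.
\item If $C$ is an irreducible curve with $D\cdot C<0$, then $C\subset\Bm(D)$.
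\end{enumerate}
Recall also that a complex variety is not a countable union of proper closed subsets. Hence $\Bm(D)\neq X$ when $D$ is pseudoeffective. For the same reason, if $\Bm(D)$ contains a dense open subset of an irreducible curve, then it contains the whole curve.
\end{rem}

\subsection{Pseudoeffective thresholds}\label{S:threshold}

Let $V$ be a smooth projective variety, $H$ a big $\bQ$-divisor on $V$, and $B$ a nonzero effective divisor. The \textit{pseudoeffective threshold}
$$\tau(H,B):=\max\{s\in\bR\mid H-sB\text{ is pseudoeffective}\}$$
is a positive real number, and $H-sB$ is big for $0\leq s<\tau(H,B)$. Therefore $\tau(H,B)$ is also the supremum of the rational numbers $s\geq0$ such that some positive multiple of $H-sB$ has a nonzero section. Clearly $\tau(cH,B)=c\,\tau(H,B)$ for $c\in\bQ^{>0}$.

We will compute thresholds using the following description of the positive classes on an abelian surface.

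\begin{thm}[{\cite[\S1.5.B]{Laz04}}]\label{thm:abelian}
Let $T$ be an abelian surface, $N$ an ample divisor, and $G$ an $\bR$-divisor on $T$. Then $G$ is pseudoeffective if and only if $G^2\geq0$ and $G\cdot N\geq0$. It is ample if and only if both inequalities are strict.
\end{thm}

\subsection{Nagata's conjecture}

The next theorem was conjectured by Nagata. See \cite{Tev26} for an account of the proof.

\begin{thm}[{\cite{Ope26}}]\label{thm:nagata}
Let $p_1,\ldots,p_k\in\bP^2$ be very general points, where $k\geq10$. If a nonzero effective divisor of degree $d$ on $\bP^2$ has multiplicity $m_i$ at $p_i$, then
$$\sum_{i=1}^k m_i<d\sqrt{k}.$$
\end{thm}

\section{Proof of Theorem \ref{thm:transfer}}

We begin with the auxiliary variety. Its pseudoeffective threshold will cancel the irrational part of $\sigma$.

\begin{lemma}\label{lem:threshold}
Let $\sigma$ be a real quadratic irrational number and let $l\geq2$. Then there exist a smooth projective variety $V$ of dimension $l$, a big $\bQ$-divisor $H$, and a nonzero smooth, possibly disconnected, divisor $B$ on $V$ such that
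$$\sigma+\tau(H,B)\in\bQ.$$
\end{lemma}

\begin{proof}
Write $\sigma=u+v\sqrt e$, where $u,v\in\bQ$, $v\neq0$, and $e\geq2$ is a squarefree integer. If we replace $V$, $H$, $B$ by $V\times\bP^1$, $H\boxtimes\cO_{\bP^1}(1)$, $B\times\bP^1$, then the threshold does not change. So an example in one dimension gives examples in all larger dimensions.

Let $T$ be the product of an elliptic curve with itself. Let $F_1,F_2$ be fibres of the two projections, and let $\Delta$ be the diagonal. Set
$$N:=F_1+eF_2\quad\text{and}\quad Q:=\Delta-F_1-F_2.$$
Then $N$ is ample, and
$$N^2=2e,\quad N\cdot Q=0,\quad Q^2=-2.$$
By Theorem \ref{thm:abelian}, $\alpha N+\beta Q$ is pseudoeffective if and only if $\alpha\sqrt e\geq|\beta|$, and it is ample if and only if $\alpha\sqrt e>|\beta|$.

(1). Assume that $v>0$. Let $V:=T$, and let $B\in|3N|$ be a smooth curve. Choose an integer $b>v\sqrt e$, and let $H:=3(bN+veQ)$, which is ample. Since $H-sB\equiv3((b-s)N+veQ)$, we get $\tau(H,B)=b-v\sqrt e$.

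(2). Assume that $v<0$ and $l\geq3$. Let
$$\pi:V:=\bP_T(\cO_T(N)\oplus\cO_T(N+eQ))\to T$$
be the bundle of one-dimensional quotients, with tautological divisor $\xi$. Let $B$ be the section of $\pi$ given by the quotient $\cO_T(N)$, so that $B\sim\xi-\pi^*(N+eQ)$. For integers $m>0$ and $i\geq0$, we have
$$H^0(V,m\xi-iB)=\bigoplus_{i\leq j\leq m}H^0(T,mN+jeQ).$$
The $j$-th summand is zero if $j>m/\sqrt e$. If $j<m/\sqrt e$, then it has dimension $e(m^2-ej^2)$ by Riemann-Roch and Kodaira vanishing. Hence $\xi$ is big and $\tau(\xi,B)=1/\sqrt e$. For $H:=|v|e\,\xi$ we get $\tau(H,B)=-v\sqrt e$.

(3). Assume that $v<0$ and $l=2$. Choose an integer $k\geq10$ such that $ek$ is a square. Let $V$ be the blow up of $\bP^2$ at $k$ very general points, $\ell$ the pullback of a line, and $B$ the sum of the exceptional curves. If $0\leq s<1/\sqrt k$, then $(\ell-sB)^2>0$ and $(\ell-sB)\cdot\ell>0$, so $\ell-sB$ is big. On the other hand, if $s\geq0$ is rational and a positive multiple of $\ell-sB$ has a nonzero section, then $ks<\sqrt k$ by Theorem \ref{thm:nagata}. Thus $\tau(\ell,B)=1/\sqrt k$. For the $\bQ$-divisor $H:=|v|\sqrt{ek}\,\ell$ we get $\tau(H,B)=-v\sqrt e$.
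\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Take $V$, $H$, $B$ as in Lemma \ref{lem:threshold} with $\dim V=n-\dim Z$. Set
$$\tau:=\tau(H,B)\quad\text{and}\quad d:=\sigma+\tau\in\bQ.$$

\textit{Step 1.} We define $X$ and $D$.

Since $H-\tau B$ is pseudoeffective, we can pick a point
$$a\in V\setminus(B\cup\Bm(H-\tau B)).$$
Let $R$ be a prime divisor on $V$ through $a$, and fix $0<\epsilon<1$ such that $H-\epsilon R$ is big. Then choose a smooth prime divisor $M'\neq M$ on $Z$, so ample that $\epsilon M'-\tau M$ is ample.

The closed subsets $M\times B$ and $M'\times\{a\}$ of $Z\times V$ are smooth and disjoint. Let $X\to Z\times V$ be the blow up of their union, and let $E_1$ and $E_2$ be the respective exceptional divisors. Denote the projections by $p:X\to Z$ and $q:X\to V$. The strict transforms of $M\times V$, $Z\times B$ and $M'\times V$ are
$$S_1=p^*M-E_1,\quad S_2=q^*B-E_1,\quad S_3=p^*M'-E_2.$$
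Define the $\bQ$-divisor
$$D:=p^*(L+M')+q^*H-dE_1-E_2.$$
It is enough to prove the assertions for this $D$, since they are unaffected by passing to a Cartier multiple. As $d=\sigma+\tau$, we have
\begin{equation}\label{eq:decomposition}
D=p^*\Lambda+q^*(H-\tau B)+\sigma S_1+\tau S_2+S_3.
\end{equation}

The centre of the blow up cuts out the Cartier divisor $M'$ on $Z\times\{a\}$. Hence the strict transform of $Z\times\{a\}$ is isomorphic to $Z$, and this is our embedding $Z\subset X$. The divisors $E_1$ and $S_2$ do not meet $Z$, and $E_2|_Z=M'$ as divisors. It follows that
\begin{equation}\label{eq:restriction}
S_1|_Z=M,\quad S_2\cap Z=S_3\cap Z=\emptyset,\quad\text{and}\quad D|_Z\equiv L.
\end{equation}

\textit{Step 2.} We show that $D$ is big.

Expanding both sides, one checks that
\begin{align*}
D={}&p^*(\epsilon M'-\tau M)+q^*(H-\epsilon R)\\
&+p^*\Lambda+dS_1+(1-\epsilon)S_3+\epsilon(q^*R-E_2).
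\end{align*}
The sum on the first line is the pullback of a big $\bR$-divisor on $Z\times V$. The divisor $q^*R-E_2$ is effective because $a\in R$. So every term on the second line is pseudoeffective, and $D$ is big.

\textit{Step 3.} We show that $\Bm(D)\cap Z\subset\Bm(\Lambda)\cup M$.

By (\ref{eq:decomposition}) and Remark \ref{rem:properties},
$$\Bm(D)\subset p^{-1}(\Bm(\Lambda))\cup q^{-1}(\Bm(H-\tau B))\cup S_1\cup S_2\cup S_3.$$
The second set on the right does not meet $Z$, by the choice of $a$. The claim now follows from (\ref{eq:restriction}).

\textit{Step 4.} Let $G_j$ be effective $\bR$-divisors on $X$ whose classes converge to the class of $D$, and let $s_j$ be the coefficient of the prime divisor $S_1$ in $G_j$. We show that
\begin{equation}\label{eq:liminf}
\liminf_{j\to\infty}s_j\geq\sigma.
\end{equation}

For $z\in M\setminus M'$, let $V_z\subset X$ be the strict transform of $\{z\}\times V$. The centre of the blow up cuts out the Cartier divisor $B$ on $\{z\}\times V$. Hence $V_z\simeq V$, $E_1|_{V_z}=B$, and $E_2\cap V_z=\emptyset$. The $V_z$ form a trivial family over the connected base $M\setminus M'$, so the restriction map
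$$\rho:N^1(X)\to N^1(V_z)=N^1(V)$$
does not depend on $z$. It satisfies
$$\rho(S_1)=-B\quad\text{and}\quad\rho(D)=H-dB.$$
The $V_z$ cover a dense subset of $S_1$. So for each $j$, some $V_z$ is not contained in the support of $G_j-s_jS_1$. Therefore $\rho(G_j)+s_jB$ is the class of an effective $\bR$-divisor.

Suppose that there is $\delta>0$ such that $s_j\leq\sigma-\delta$ for infinitely many $j$. For these $j$ the class $\rho(G_j)+(\sigma-\delta)B$ is effective. Its limit
$$H-dB+(\sigma-\delta)B=H-(\tau+\delta)B$$
is then pseudoeffective, contrary to the definition of $\tau$. This proves (\ref{eq:liminf}).

\textit{Step 5.} We show that $\Bm(\Lambda)\cup M\subset\Bm(D)$.

Let $x\in Z\setminus\Bm(D)$. By Lemma \ref{lem:cone}, there are divisors $G_j$ as in Step 4 with $x\notin\Supp G_j$. Since $\sigma>0$, (\ref{eq:liminf}) gives $s_j>0$ for large $j$. Hence $x\notin S_1$, that is, $x\notin M$.

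Let $t_j:=\min\{s_j,\sigma\}$, so that $t_j\to\sigma$. The divisor $G_j-t_jS_1$ is effective and its support misses $x$. It therefore restricts to an effective $\bR$-divisor on $Z$ whose support misses $x$. By (\ref{eq:restriction}), the classes of these restrictions converge to $L-\sigma M=\Lambda$. Thus $x\notin\Bm(\Lambda)$ by Lemma \ref{lem:cone}.
\end{proof}

\section{\texorpdfstring{Failure of closedness for $\Bm(D)$}{Failure of closedness for the diminished base locus}}

We now find a threefold $Z$ and a divisor $\Lambda$ as in Theorem \ref{thm:transfer} such that $\Bm(\Lambda)$ is not closed. The threefold is fibred in K3 surfaces, and the curves responsible for the failure lie in one special fibre.

On a product of copies of $\bP^1$, and on any of its subvarieties, $h_i$ denotes the pullback of $\cO_{\bP^1}(1)$ from the $i$-th factor. By an \textit{$i$-line} we mean a fibre of the projection which forgets the $i$-th factor.

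\subsection{K3 surfaces}\label{S:K3}

Here we construct a K3 surface $S$ with an automorphism $\gamma$ and a smooth rational curve $C$ whose orbit under $\gamma$ is infinite. Surfaces of this type and their involutions were studied by Baragar \cite{Bar11}.

Let $x,y,z$ be affine coordinates on $(\bP^1)^3$, and let $C$ be the $1$-line $\{y=z=0\}$. Let $S$ be a general surface of multidegree $(2,2,2)$ containing $C$.

\begin{lemma}\label{lem:S}
The surface $S$ is a smooth K3 surface. It contains no $2$-line, no $3$-line, and no $1$-line other than $C$.
\end{lemma}

\begin{proof}
The linear system has base locus $C$, so $S$ is smooth away from $C$ by Bertini's theorem. Modulo $(y,z)^2$, the equation of $S$ is $y\,u(x)+z\,v(x)$, where $u,v$ are general sections of $\cO_{\bP^1}(2)$. They have no common zero, so $S$ is smooth along $C$. It is a K3 surface by adjunction and the Lefschetz theorem.

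The $i$-lines disjoint from $C$ form two-dimensional families, and each of them imposes three conditions on the linear system. The $i$-lines different from $C$ which meet $C$ form one-dimensional families, and each of them imposes two conditions. So a general member contains none of these lines.
\end{proof}

On $S$ we have
$$C^2=-2,\quad h_1\cdot C=1,\quad\text{and}\quad h_2\cdot C=h_3\cdot C=0.$$
Let $\phi_i:S\to\bP^1\times\bP^1$ be the projection forgetting the $i$-th factor. It has degree two, and its covering involution $j_i$ is an automorphism because $S$ is a K3 surface. Clearly $j_i^*h_k=h_k$ for $k\neq i$. We claim that
\begin{equation}\label{eq:j}
\begin{aligned}
j_1^*h_1&\sim 2h_2+2h_3-h_1-C, &\qquad j_1^*C&=C,\\
j_2^*h_2&\sim 2h_1+2h_3-h_2, &\qquad j_2^*C&\sim h_3-C,\\
j_3^*h_3&\sim 2h_1+2h_2-h_3, &\qquad j_3^*C&\sim h_2-C.
\end{aligned}
\end{equation}
Indeed, $\phi_{i*}h_i$ has bidegree $(2,2)$. For $i=2,3$ the morphism $\phi_i$ is finite by Lemma \ref{lem:S}, so $G+j_i^*G=\phi_i^*\phi_{i*}G$ for every divisor $G$. As $\phi_{2*}C=\{z=0\}$ and $\phi_{3*}C=\{y=0\}$, this gives the last two lines of (\ref{eq:j}). The only curve contracted by $\phi_1$ is $C$. Hence $j_1(C)=C$, and $h_1+j_1^*h_1+mC\sim2h_2+2h_3$ for some integer $m$. Intersecting with $C$ gives $m=1$.

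Let $\gamma:=j_1\circ j_2\circ j_3$.

\begin{lemma}\label{lem:orbit}
The curves $\gamma^m(C)$, $m\geq1$, are pairwise distinct.
\end{lemma}

\begin{proof}
To a curve $\Gamma\subset S$ we attach the numbers $d_i:=h_i\cdot\Gamma$ and $c:=C\cdot\Gamma$. Applying $j_3$, $j_2$ and $j_1$ in turn and using (\ref{eq:j}), we find that the numbers attached to $\gamma(\Gamma)$ are
\begin{align*}
d_3'&=2d_1+2d_2-d_3, & d_2'&=2d_1+2d_3'-d_2,\\
c'&=d_3'-d_2+c, & d_1'&=2d_2'+2d_3'-d_1-c'.
\end{align*}
Assume that
\begin{equation}\label{eq:ineq}
d_1\geq d_2\geq d_3>0\quad\text{and}\quad 0\leq c\leq d_2.
\end{equation}
Then we obtain successively
$$d_3'\geq2d_1,\quad d_2'\geq2d_3',\quad 0\leq c'\leq d_3',\quad\text{and}\quad d_1'\geq2d_2'.$$
So $\gamma(\Gamma)$ also satisfies (\ref{eq:ineq}), and $d_1'\geq8d_1$.

For $C$ we have $(d_1,d_2,d_3,c)=(1,0,0,-2)$. For $\gamma(C)$ we then get $(15,6,2,0)$, which satisfies (\ref{eq:ineq}). Hence $h_1\cdot\gamma^m(C)$ is strictly increasing in $m$.
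\end{proof}

\subsection{Calabi-Yau threefolds}\label{S:CY}

Next we embed $S$ in a Calabi-Yau threefold $Z$, and find a divisor $\Lambda$ with coefficients in $\bQ(\sqrt5)$ such that $\Bm(\Lambda)$ contains all the curves $\gamma^m(C)$ but no surface. The threefold is of Wehler type. We refer to Cantat and Oguiso \cite{CO15} for the birational geometry of such varieties, but we prove what we use.

Let $F$ be the equation of $S$, and let $[t_0:t_1]$ be coordinates on a fourth copy of $\bP^1$. Define
$$Z:=\{t_0^2F+t_1G=0\}\subset(\bP^1)^4,$$
where $G$ is a general form of multidegree $(2,2,2,1)$. Then $S=Z\cap\{t_1=0\}$ is a smooth Cartier divisor on $Z$, so $Z$ is smooth along $S$. It is smooth elsewhere by Bertini's theorem. By the Lefschetz theorem, $h_1,\ldots,h_4$ is a basis of $\Pic(Z)$ and of $N^1(Z)$.

Fix $i\in\{1,2,3\}$. The $i$-lines of $(\bP^1)^4$ outside $\{t_1=0\}$ form a three-dimensional family, and each of them imposes three conditions on $G$. Together with Lemma \ref{lem:S}, this shows that $Z$ contains only finitely many $i$-lines. Let $U_i\subset Z$ be their complement. Forgetting the $i$-th factor makes $U_i$ a finite double cover of the complement of a finite set in $(\bP^1)^3$. Let $\iota_i:U_i\to U_i$ be the covering involution. It agrees with $j_i$ on $S\cap U_i$.

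Since $Z\setminus U_i$ has codimension at least two, $\iota_i$ acts on the divisors of $Z$ and on $N^1(Z)$. The argument used for (\ref{eq:j}) gives
\begin{equation}\label{eq:iota}
\iota_i^*h_i=-h_i+2\sum_{k\neq i}h_k,\quad\text{and}\quad\iota_i^*h_k=h_k\ \text{ for }k\neq i,
\end{equation}
where $k$ ranges over $\{1,2,3,4\}$. For $w\in U_i$, the map $\iota_i^*$ sends the cone $P_w$ onto $P_{\iota_i(w)}$. So by Lemma \ref{lem:cone}, for every $\Theta\in N^1(Z)$ and $w\in U_i$ we have
\begin{equation}\label{eq:transport}
w\in\Bm(\Theta)\iff\iota_i(w)\in\Bm(\iota_i^*\Theta).
\end{equation}

Let $\sigma:=\frac{3-\sqrt5}{2}$, so that $0<\sigma<1$ and $\sigma^2-3\sigma+1=0$. Set
\begin{equation}\label{eq:Lambda}
\Lambda:=(h_2+h_3+2h_4)-\sigma(h_1+h_2+2h_4).
\end{equation}
Let $\Lambda_0:=\Lambda$ and $\Lambda_i:=\iota_i^*\Lambda_{i-1}$ for $i=1,2,3$. Using (\ref{eq:iota}) and the relations $1-3\sigma=-\sigma^2$ and $1-2\sigma=\sigma(1-\sigma)$, we get
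\begin{equation}\label{eq:cycle}
\begin{aligned}
\Lambda_0&=-\sigma h_1+(1-\sigma)h_2+h_3+2(1-\sigma)h_4,\\
\Lambda_1&=\sigma\big(-\sigma h_2+(1-\sigma)h_3+h_1+2(1-\sigma)h_4\big),\\
\Lambda_2&=\sigma^2\big(-\sigma h_3+(1-\sigma)h_1+h_2+2(1-\sigma)h_4\big),\\
\Lambda_3&=\sigma^3\Lambda_0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:upper}
The set $\Bm(\Lambda)$ is contained in a countable union of curves. In particular, $\Lambda$ is pseudoeffective.
\end{lemma}

\begin{proof}
Consider the operator $\Psi:=\iota_1^*\iota_2^*\iota_3^*$ on $N^1(Z)$. It is defined over $\bQ$, has determinant $-1$, and fixes $h_4$. By (\ref{eq:cycle}), we have $\Psi(\Lambda)=\sigma^{-3}\Lambda$. The Galois conjugate of $\sigma$ is $\sigma^{-1}$, so the eigenvalues of $\Psi$ are
$$\sigma^{-3},\quad\sigma^3,\quad1,\quad-1.$$
Choose an ample class $\Theta$ such that $\Theta+\Lambda$ is ample. As $\sigma^{-3}$ is the dominant eigenvalue, we have $\sigma^{3m}\Psi^m(\Theta)\to b\Lambda$ for some $b\in\bR$. The operator $\Psi$ preserves effective classes, so $b\Lambda$ is pseudoeffective. Since $h_1,h_4$ are nef and $\Lambda\cdot h_1\cdot h_4=2(2-\sigma)>0$, we get $b\geq0$. Thus
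\begin{equation}\label{eq:limit}
\Lambda=\lim_{m\to\infty}\frac{\sigma^{3m}}{b+1}\Psi^m(\Theta+\Lambda),\quad\text{where }b+1>0.
\end{equation}

Let $W_m\subset Z$ be the open set of points to which the first $3m$ maps of the sequence $\iota_1,\iota_2,\iota_3,\iota_1,\ldots$ can be applied in turn, each $\iota_i$ being applied at a point of $U_i$. As each $\iota_i$ is an automorphism of $U_i$, the set $Z\setminus W_m$ has dimension at most one. By (\ref{eq:transport}) and the ampleness of $\Theta+\Lambda$, the set $W_m$ does not meet $\Bm(\Psi^m(\Theta+\Lambda))$. By (\ref{eq:limit}) and Lemma \ref{lem:cone}, it follows that $\bigcap_mW_m$ does not meet $\Bm(\Lambda)$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\gamma^m(C)\subset\Bm(\Lambda)$ for every $m\geq0$.
\end{lemma}

\begin{proof}
Since $\Lambda\cdot C=-\sigma<0$, we have $C\subset\Bm(\Lambda)$.

We claim that for $i=1,2,3$ and every irreducible curve $\Gamma\subset S$,
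$$\Gamma\subset\Bm(\Lambda_i)\implies j_i(\Gamma)\subset\Bm(\Lambda_{i-1}).$$
Note that $\Lambda_{i-1}=\iota_i^*\Lambda_i$. If $\Gamma$ meets $U_i$, then by (\ref{eq:transport}) the set $\Bm(\Lambda_{i-1})$ contains a dense open subset of $j_i(\Gamma)$. It then contains $j_i(\Gamma)$ by Remark \ref{rem:properties}. If $\Gamma$ does not meet $U_i$, then it is an $i$-line, so $i=1$ and $\Gamma=C$ by Lemma \ref{lem:S}. In this case $j_1(\Gamma)=C\subset\Bm(\Lambda_0)$. This proves the claim.

By (\ref{eq:cycle}), we have $\Bm(\Lambda_3)=\Bm(\Lambda)$. Applying the claim for $i=3,2,1$, we see that $\Gamma\subset\Bm(\Lambda)$ implies $\gamma(\Gamma)\subset\Bm(\Lambda)$. We conclude by induction on $m$.
\end{proof}

\subsection{Big line bundles}

It remains to pass from $\Lambda$ to a line bundle.

The linear system $|h_1+h_2+2h_4|$ on $Z$ is base point free and defines a generically finite morphism. So its general member $M$ is smooth and irreducible, and $M\neq S$. Choose $L\in|h_2+h_3+2h_4|$. By (\ref{eq:Lambda}) and Lemma \ref{lem:upper}, the divisor $L-\sigma M\equiv\Lambda$ satisfies the assumptions of Theorem \ref{thm:transfer}.

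\begin{rem}
For $n=5$ the outcome is as follows. Let $V$ be the blow up of $\bP^2$ at twenty very general points, $B$ the exceptional divisor, and $\ell$ the pullback of a line. Then $\tau(5\ell,B)=\frac{\sqrt5}{2}$, so $d=\frac32$. The fivefold $X$ is the blow up of $Z\times V$ along $M\times B$ and $M'\times\{a\}$, and the big Cartier divisor is
$$2p^*(L+M')+10q^*\ell-3E_1-2E_2.$$
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n\geq5$. By Theorem \ref{thm:transfer}, there exist a smooth projective variety $X\supset Z$ of dimension $n$ and a big Cartier divisor $D$ on $X$ such that
$$\Bm(D)\cap S=(\Bm(\Lambda)\cup M)\cap S.$$
By Lemma \ref{lem:upper}, this set lies in a countable union of curves, so $S\not\subset\Bm(D)$. By Lemmas \ref{lem:orbit} and \ref{lem:lower}, it contains the infinitely many smooth rational curves $\gamma^m(C)$, so it is Zariski dense in $S$. Therefore $\Bm(D)$ is not Zariski closed.
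\end{proof}

\begin{thebibliography}{ELMNP06}

\bibitem[Bar11]{Bar11}
A.~Baragar, \textit{The ample cone for a K3 surface}, Canad. J. Math. \textbf{63} (2011), 481--499.

\bibitem[Bou04]{Bou04}
S.~Boucksom, \textit{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 45--76.

\bibitem[CO15]{CO15}
S.~Cantat and K.~Oguiso, \textit{Birational automorphism groups and the movable cone theorem for Calabi-Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. \textbf{137} (2015), 1013--1044.

\bibitem[Cut86]{Cut86}
S.~D. Cutkosky, \textit{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[ELMNP06]{ELMNP06}
L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye, and M.~Popa, \textit{Asymptotic invariants of base loci}, Ann. Inst. Fourier (Grenoble) \textbf{56} (2006), 1701--1734.

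\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, \textit{Positivity in algebraic geometry I}, Ergeb. Math. Grenzgeb. (3) \textbf{48}, Springer, Berlin, 2004.

\bibitem[Les14]{Les14}
J.~Lesieutre, \textit{The diminished base locus is not always closed}, Compos. Math. \textbf{150} (2014), 1729--1741.

\bibitem[Nak04]{Nak04}
N.~Nakayama, \textit{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, Mathematical Society of Japan, Tokyo, 2004.

\bibitem[Ope26]{Ope26}
OpenAI, \textit{Nagata's conjecture for plane curves}, preprint, September 2026, available at \texttt{github.com/openai/math}.

\bibitem[Tev26]{Tev26}
J.~Tevelev, \textit{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050, 2026.

\end{thebibliography}

\end{document}
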